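\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathpazo,hyperref}

\swapnumbers
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[theorem]{Definition}
\numberwithin{equation}{subsection}

\newcommand{\C}{\mathbf C}
\newcommand{\Z}{\mathbf Z}
\newcommand{\CA}{\mathcal A}
\newcommand{\CD}{\mathcal D}
\newcommand{\CK}{\mathcal K}
\newcommand{\CO}{\mathcal O}
\newcommand{\CT}{\mathcal T}
\newcommand{\CV}{\mathcal V}
\newcommand{\CX}{\mathcal X}
\newcommand{\CY}{\mathcal Y}
\newcommand{\bL}{\mathbf L}
\newcommand{\Pt}{\mathsf{Pt}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Alc}{\mathrm{Alc}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\RG}{\mathrm R\Gamma}
\newcommand{\vac}{|0\rangle}
\newcommand{\defterm}[1]{\textbf{\emph{#1}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
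\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\colim}{colim}

\title{Monopoles and duality for raviolo vertex algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We attach a raviolo vertex algebra to a connected reductive group, a representation and a Chern--Simons level.
It models all local operators, monopoles included, in the holomorphic-topological twist of the corresponding three-dimensional $\mathcal N=2$ gauge theory, and its character is the superconformal index.
We then prove a non-abelian Seiberg-like duality: for $k>N_f/2$, the theories $U(r)_k$ and $U(k+N_f/2-r)_{-k}$ with $N_f$ fundamental chiral multiplets have isomorphic raviolo vertex algebras.
The proof combines level-rank duality with the representation theory of rational Cherednik algebras.
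\end{abstract}

\maketitle
\tableofcontents

Garner and Williams \cite{GW} introduced raviolo vertex algebras to describe local operators in twists of three-dimensional $\mathcal N=2$ theories, and showed that they are equivalent to the $1$-shifted Poisson vertex algebras of \cite{OY,CDG}.
For gauge theories they obtain the perturbative algebra by BRST reduction and treat the monopoles of a free abelian vector multiplet.
They leave the general non-perturbative algebra as an open problem.
This is the algebra one needs in order to study dualities, which mix monopoles with polynomials in the fields.
Here we construct it for any connected gauge group, matter representation and level, and we prove that it satisfies a non-abelian duality.

Zeng \cite{Zeng} constructed the non-perturbative operators of abelian theories and matched their characters with the index.
For non-abelian groups, Costello, Dimofte and Gaiotto \cite{CDG} described boundary monopoles using the affine Grassmannian, and Dimofte, Niu and Py \cite{DNP} studied line operators perturbatively.
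With twice as much supersymmetry there is the Coulomb branch of Braverman, Finkelberg and Nakajima \cite{BFN}, and Niu's construction for four-dimensional theories \cite{Niu}.
From these works we take the space of Hecke modifications, and the principle that local operators are endomorphisms of the trivial line operator.
We know of no earlier construction of the full algebra for non-abelian $\mathcal N=2$ theories.
Nor do we know an earlier proof of a Seiberg-like duality for it beyond equalities of characters, for which see \cite{HYY}.

In Section \ref{sec:family} we show that a factorizing family of associative dg algebras has a raviolo vertex algebra as its cohomology (Theorem \ref{thm:family}).
A statement of this kind is expected, see \cite{Butson,Zeng,GW}, and Tamarkin \cite{Tamarkin} gave a version for the deformation complex of a chiral algebra.
In Section \ref{sec:gauge} we apply it to sheaves on loop spaces and obtain the algebra of a gauge theory (Theorem \ref{thm:main}).
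In Section \ref{sec:index} we filter this algebra by monopole charge.
Each sector contributes the corresponding term of the superconformal index (Theorem \ref{thm:index}).

The main result is Theorem \ref{thm:duality} in Section \ref{sec:duality}.
It realizes the duality
\[
U(r)_k \text{ with } N_f \text{ fundamentals}
\quad\longleftrightarrow\quad
U(r')_{-k} \text{ with } N_f \text{ fundamentals},
\]
where $r'=k+N_f/2-r\geq1$ and $k>N_f/2$, as an isomorphism of raviolo vertex algebras.
This duality was proposed by Benini, Closset and Cremonesi \cite{BCC} as a chiral version of Giveon--Kutasov duality.
We use the interface of free fermions proposed by Dimofte, Gaiotto and Paquette \cite{DGP}, and along the way we prove their duality between Dirichlet and Neumann boundary operators for these theories (Proposition \ref{prop:boundary}).
The new point is that any failure of the duality is measured by torsion modules over a rational Cherednik algebra at parameter $1/(r+r')$.
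Such modules can only be detected by $r+r'$ or more flavors, and $N_f<r+r'$ is exactly the condition $k>N_f/2$.

We do not treat superpotentials.
In particular, we do not prove the dualities with both fundamentals and antifundamentals, whose dual side contains mesons.

Throughout, we work over $\C$ with the Koszul rule of signs, and tensor products and fiber products are derived.
We write $\CO=\C[\![t]\!]$, $\CK=\C(\!(t)\!)$ and $n_\pm=\max(\pm n,0)$.

\section{Operator products from factorization}
\label{sec:family}

Multiplication along the topological direction is associative, and operators at distinct points of the holomorphic plane commute.
We formalize this and extract the singular part of the OPE from it.

\subsection{Factorization families}

Let $\Pt$ be the following colored operad.
A color is a pair $(R,J)$, where $R$ is a smooth commutative algebra and $J\subset R$ is a finite set, viewed as a set of moving points on the $t$-line.
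An operation from $(R_1,J_1),\dots,(R_k,J_k)$ to $(R,J)$ consists of homomorphisms $\phi_i\colon R_i\to R$ and maps $\iota_i\colon J_i\to J$.
We require that $\iota_i(z)-\iota_i(z')=\phi_i(z-z')$, and that $\iota_i(z)-\iota_j(z')$ be invertible for $i\neq j$.

\begin{dfn}
A \defterm{factorization family} is a $\Pt$-algebra $A$ in the symmetric monoidal $\infty$-category of associative dg algebras such that $A(R,\emptyset)=R$ functorially, and such that
\[
A(R,J)\otimes_RR'\to A(R',\phi(J))
\]
is an equivalence for every $\phi\colon R\to R'$.
\end{dfn}

The operations involving $(R,\emptyset)$ make $A(R,J)$ an $R$-algebra and make all operations linear.
Put $\CV=H^\bullet A(\C,\{0\})$.
For $z\in J$, the operation $0\mapsto z$ gives an algebra map $A(\C,\{0\})\otimes R\to A(R,J)$, which we write $a\mapsto a(z)$.
It is an equivalence when $J=\{z\}$.

\subsection{The singular terms}

\begin{theorem}
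\label{thm:family}
For a factorization family $A$, the graded algebra $\CV$ is naturally a raviolo vertex algebra whose normal-ordered product is the given product.
The opposite family gives the algebra $\CV^{op}$, in which the singular terms of all OPEs have the opposite sign.
\end{theorem}

\begin{proof}
By \cite[Section 3.5]{GW} it suffices to construct a $1$-shifted Poisson vertex algebra.
Let $R=\C[z_1,z_2,z_3]$ and $z_{ij}=z_i-z_j$.
Write $A_{12}=A(R,\{z_1,z_2\})$, and so on.
For $g\in R$ let $\Gamma_gM$ be the fiber of $M\to M[g^{-1}]$.
By base change, for $z_j\in J$ the map $A_j\to A_J$ is an equivalence on the diagonal where all points of $J$ coincide.
It is therefore an equivalence on every infinitesimal neighborhood of that diagonal, and on local cohomology along it.

\emph{Translation.}
There are thus unique linear maps $\tau_n$ on $\CV$ such that
\[
a(z_1)=\sum_n z_{12}^n\,(\tau_na)(z_2)
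\]
modulo each power of $z_{12}$.
The coefficients are constant because the situation is a translate of the one with $z_2=0$.
The series $\tau(x)=\sum x^n\tau_n$ is multiplicative, and using three points gives $\tau(x+y)=\tau(y)\tau(x)$.
Hence $\tau(x)=e^{x\partial}$ for a derivation $\partial$.

\emph{The bracket.}
For cofibrant dg algebras $P,P'$ with free product $P*P'$, the commutator is a natural map from the complex $P\otimes P'$ to the kernel of the surjection $P*P'\to P\otimes P'$.
Let $J=J_1\sqcup J_2$, and let $g$ be the product of the differences between points of $J_1$ and points of $J_2$.
The operations give compatible algebra maps $A_{J_1}*A_{J_2}\to A_J$ and $A_{J_1}\otimes_R A_{J_2}\to A_J[g^{-1}]$.
Passing to fibers, we get an $R$-linear lift of the commutator,
\begin{equation}
\label{eq:comm}
[-,-]\colon A_{J_1}\otimes_RA_{J_2}\to\Gamma_gA_J .
\end{equation}
It is natural in $J_1,J_2$, graded antisymmetric, and a derivation in each variable.

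The cohomology of $\Gamma_{z_{12}}A_{12}$ is $H^1_{z_{12}}(R)\otimes\CV$, with $\CV$ inserted at $z_2$.
Let $\delta^{(n)}(z_{12})$ be the class of $z_{12}^{-n-1}$, which has degree one.
We define $a_{(n)}b$ by the finite expansion
\[
[a(z_1),b(z_2)]=\sum_{n\geq0}\delta^{(n)}(z_{12})\,(a_{(n)}b)(z_2).
\]
The classes $\delta^{(n)}$ vanish when supports are forgotten.
So $a(z_1)$ and $b(z_2)$ commute in $H^\bullet A_{12}$, and restriction to the diagonal shows that $\CV$ is commutative.

Since $\delta^{(0)}(z_{21})=-\delta^{(0)}(z_{12})$, antisymmetry and the derivation property of \eqref{eq:comm} give the skew-symmetry and Leibniz rule of \cite[Section 3.4]{GW}.
Now take $J_1=\{z_1,z_3\}$ and $J_2=\{z_2\}$, and work modulo $z_{31}^2$, where $a(z_3)=a(z_1)+z_{31}(\partial a)(z_1)$.
Naturality gives
\[
[(\partial a)(z_1),b(z_2)]=\partial_{z_1}[a(z_1),b(z_2)],
\]
which is the translation axiom.

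\emph{The Jacobi identity.}
Choose cocycles $a_1,a_2,a_3$.
For a graph $\Theta$ on $\{1,2,3\}$, let $F_\Theta$ be the algebra generated by the $a_i$ with relations $[a_i,a_j]=0$ for the edges $ij$.
Let $A_\Theta$ be obtained from $A_{123}$ by inverting $z_{ij}$ for the edges $ij$.
The algebra $F_\Theta$ is the homotopy colimit, over the cliques of $\Theta$, of the tensor products of the free algebras on the $a_i$ in the clique.
Indeed, it is one such tensor product, or a free product, or an amalgamated product of two free extensions.
The operations of $\Pt$ therefore give a map of cubical diagrams $F_\Theta\to A_\Theta$.

The fiber of
\[
A_\emptyset\to\lim_{|\Theta|\geq2}A_\Theta
\]
is the local cohomology of $A_{123}$ along the small diagonal.
This is because the three open sets on which one point differs from the other two cover the complement of that diagonal, and any two of them meet in the configuration space.
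Each element $[a_i,[a_j,a_k]]$ vanishes in $F_\Theta$ for $|\Theta|\geq2$, so it defines a class in this local cohomology.
These classes satisfy the Jacobi identity, because it holds in $F_\emptyset$.

It remains to identify the classes.
The element $[a_1,[a_2,a_3]]$ already vanishes for $\Theta=\{23\}$ and for $\Theta=\{12,13\}$.
So its class comes from the total fiber of the square formed by these two graphs, the empty graph and the triangle.
On this square the map $F_\Theta\to A_\Theta$ factors through the free product or tensor product of $A_1$ with $A_{23}$ or $A_{23}[z_{23}^{-1}]$.
Hence the class is the iterate of \eqref{eq:comm} in $\Gamma_{z_{12}z_{13}}\Gamma_{z_{23}}A_{123}$.
By linearity, and naturality for $\{z_3\}\subset\{z_2,z_3\}$, it equals
\[
\sum_{m,n}(-1)^{|a_1|}\,\delta^{(m)}(z_{23})\,\delta^{(n)}(z_{13})\,(a_{1(n)}a_{2(m)}a_3)(z_3).
\]
The other two classes are obtained by permuting indices.
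Comparing coefficients gives the Jacobi identity for the modes.

Finally, passing to opposite algebras changes the sign of \eqref{eq:comm}.
\end{proof}

The singular modes have degree $-1$, so $a\mapsto(-1)^{|a|}a$ is an isomorphism $\CV^{op}\simeq\CV$.
We keep the notation $\CV^{op}$ because it records a reversal of the topological direction.

\section{The raviolo vertex algebra of a gauge theory}
\label{sec:gauge}

Fix a connected reductive group $G$, a finite-dimensional representation $N$, and a virtual representation $\rho$, which will specify the level.
Line operators will be twisted sheaves on the loop space of $N/G$.

\subsection{Sheaves}

Let $\CT$ be the category of derived stacks that admit an affine faithfully flat cover by the spectrum of a connective commutative dg algebra with bounded cohomology.
For $T\in\CT$, let $\CD(T)$ be the ind-completion of the category of perfect complexes on $T$.
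The functor $\RG(T,-)=\Hom(\CO_T,-)$ then commutes with colimits.
We extend $\CD$ by limits to presheaves of spaces on $\CT$, and we take all colimits of spaces in this presheaf category.

Call a map $\pi$ of presheaves \defterm{admissible} if, after any base change, $\pi^*$ has a left adjoint $\pi_!$ satisfying base change and the projection formula.

\begin{lemma}
\label{lem:adm}
Admissible maps are stable under composition, base change and colimits in the source.
A map is admissible if its pullback to each $T\in\CT$ is schematic, proper, almost finitely presented and of finite Tor-amplitude.
\end{lemma}

\begin{proof}
For a colimit of maps $\pi_\alpha$ we take $\pi_!=\colim\pi_{\alpha!}$.
Stability under composition and base change is immediate.
For the maps in the second statement, $\pi_*$ preserves perfect complexes and commutes with base change \cite[Section 6.1.3]{SAG}.
So $\pi_!P=(\pi_*P^\vee)^\vee$ works on perfect complexes, and it extends to ind-objects and to limits.
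\end{proof}

By a \defterm{gerbe} we mean a map to the presheaf $T\mapsto B\mathrm{Pic}(T)$, where $\mathrm{Pic}(T)$ is the space of invertible perfect complexes.
A gerbe twists $\CD$, and the lemma still applies because a gerbe is trivial on each $T$.

We use the standard fact that a functor with such adjoints extends to spans \cite[Sections 11--12]{Barwick}.
Thus $\CD$ is a lax symmetric monoidal functor on the category whose objects are presheaves with gerbes, and whose morphisms are spans with admissible right leg.
A span acts by pullback followed by $\pi_!$.

\subsection{Loop spaces}

Let $(R,J)$ be a color, $S=\Spec R$ and $J'\subset J$.
Put $f=\prod_{z\in J}(t-z)$ and $g=\prod_{z\in J'}(t-z)$.
For an $R$-algebra $R'$, let $\CO_J$ be the $f$-adic completion of $R'[t]$.

Let $\CY_{J',J}$ be the presheaf over $S$ classifying pairs $(E,X)$ of the following kind.
Here $E$ is a $G$-bundle on $\Spec\CO_J[g^{-1}]$ that admits an extension to $\Spec\CO_J$, and $X$ is a section of the associated bundle $N_E$.
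The two extreme cases are the spaces of arcs and of loops,
\[
\CX_J=\CY_{\emptyset,J}=N(\CO_J)/G(\CO_J)\in\CT,\qquad \CY_J=\CY_{J,J}.
\]

\begin{lemma}
\label{lem:loops}
\begin{enumerate}
\item $\CY_{J',J}$ is a colimit of classical (that is, underived) objects of $\CT$.
\item The restriction map $\CY_{J',J}\to\CY_J$ is admissible.
\item For $J''\subset J'\subset J$ we have $\CY_{J'',J}=\CY_{J'',J'}\times_{\CY_{J'}}\CY_{J',J}$.
If $J$ is a union of subsets with invertible mutual differences, then $\CY_{J',J}$ is the corresponding product over $S$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Gr_{J'}\to S$ be the Beilinson--Drinfeld Grassmannian.
A formally smooth derived ind-scheme which is locally almost of finite type is, on bounded test rings, the colimit of its classical closed subschemes \cite[Section 9]{GR}.
This is applied there to the affine Grassmannian, and the same deformation theory applies when the points move.
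The statement passes to test objects in $\CT$ by flat descent, since the mapping spaces involved are uniformly truncated.
In particular, $\Gr_{J'}^n$ is the colimit of its classical $G(\CO_J)$-stable closed subschemes $Z$, projective over $S$.

The map $N(\CO_J[g^{-1}])/G(\CO_J)\to\CY_{J',J}$ is surjective on components of $T$-points.
The $n$th term of its \v Cech nerve is the colimit of the classical stacks
\[
\big(g^{-p}N(\CO_J)\times_S Z\big)/G(\CO_J),\qquad Z\subset\Gr_{J'}^n,\quad p\geq0 .
\]
This proves (1).

Each of these stacks maps to $\CY_J$ by a composite of three maps.
The first forgets $Z$; it is proper, and has finite Tor-amplitude because $S$ is smooth.
The second is the inclusion $g^{-p}N(\CO_J)\subset N(\CO_J[f^{-1}])$; its pullback to any $T$ is a colimit of derived zero loci of sections of vector bundles.
The third forgets the extension of the bundle, and has fiber $\Gr_J$.
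So (2) follows from Lemma \ref{lem:adm}.

The first statement of (3) is Beauville--Laszlo gluing of bundles and their sections along $g$, which holds for derived rings \cite[Section 7.4]{SAG}.
An extension over $\Spec\CO_{J'}$ glues to an extension over $\Spec\CO_J$, so the condition that bundles extend is respected.
The second statement is the Chinese remainder theorem.
\end{proof}

By (1), the presheaves $\CY_{J',J}$ and their products over $\C$ are left Kan extended from classical test objects.
Gerbes and sheaves on them, together with their compatibilities, may therefore be specified on classical test objects only.

Let $E,E'$ be two extensions of the same bundle.
The lattices $\rho_E,\rho_{E'}$ have a relative determinant
\[
\det(E':E)=\det(\rho_{E'}/L)\otimes\det(\rho_E/L)^{-1},
\]
where $L$ is any small lattice.
We place the determinant of a vector bundle in cohomological degree equal to its rank.

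We give $\CY_{J',J}$ the gerbe for which a twisted sheaf is a family $M_E$, indexed by the extensions, with transitive isomorphisms $M_E\simeq M_{E'}\otimes\det(E':E)$.
These gerbes are compatible with the restriction maps and products of Lemma \ref{lem:loops}.
They are canonically trivial on $\CX_J$.

\subsection{The main definition}

Consider an operation of $\Pt$ with target $(R,J)$, and let $J'$ be the union of the images of the $J_i$.
Restricting to discs and translating gives a span
\[
\prod_i\CY_{J_i}\longleftarrow\CY_{J',J}\longrightarrow\CY_J .
\]
By Lemma \ref{lem:loops}, these spans have admissible right legs and compose as the operations do.
They form a $\Pt$-algebra in spans, so the categories $\CD(\CY_J)$ form a $\Pt$-algebra.
The nullary operation selects the object $\mathbf 1_J=i_!\CO$, where $i\colon\CX_J\to\CY_J$.
This is the trivial line operator.

Taking endomorphisms of the marked object is a lax symmetric monoidal functor from pointed linear categories to algebras \cite[Section 4.8.5]{HA}.
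We therefore obtain a $\Pt$-algebra
\[
A(R,J)=\End(\mathbf 1_J).
\]

\begin{dfn}
The \defterm{algebra of local operators} of the gauge theory $(G,N,\rho)$ is $\CV(G,N,\rho)=H^\bullet A(\C,\{0\})$.
\end{dfn}

\begin{theorem}
\label{thm:main}
The algebras $A(R,J)$ form a factorization family.
Hence $\CV(G,N,\rho)$ is a raviolo vertex algebra.
If $J=J_1\sqcup J_2$ with invertible mutual differences, then $A(R,J_1)\otimes_RA(R,J_2)\to A(R,J)$ is an equivalence.
\end{theorem}

\begin{proof}
Clearly $A(R,\emptyset)=R$.
By adjunction, $A(R,J)=\RG(\CX_J,\CA)$ with $\CA=i^*i_!\CO$.
Since $i$ is admissible, $\CA$ commutes with base change in $R$, and it is an external product when $J=J_1\sqcup J_2$ as in the statement.
For perfect complexes, cohomology on $\CX_J$ is computed by a bounded below cosimplicial complex, so it satisfies base change between smooth algebras and the K\"unneth formula.
Both properties pass to ind-objects.
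Now apply Theorem \ref{thm:family}.
\end{proof}

From now on we drop $J$ from the notation when $(R,J)=(\C,\{0\})$, and we write $G_\CO$, $N_\CO$, $N_\CK$ for arcs and loops.
The fiber product $\CX\times_\CY\CX$ is the space of maps from the raviolo to $N/G$ used in \cite{BFN}.
It classifies triples $(E,E',X)$ with $X$ regular in both bundles.
Base change, the Koszul resolution and Grothendieck duality give
\begin{equation}
\label{eq:A}
\CA=\colim_{Z\subset\Gr}\ \C[N_\CO]\otimes\RG\big(Z,\ \omega_Z\otimes\det(E':E)\otimes\Lambda^\bullet(N_\CK/N_{E'})\big).
\end{equation}
Here $E$ is the trivial bundle, $E'\in Z$, and $\omega_Z$ is the dualizing complex.
The space $\Lambda^n$ lies in degree $n$, and the differential includes the wedge product with $X\in N_\CO$.

Fix a rational number $0<s<1$.
Rescaling $t$ acts on the whole construction, and we let it act on $N$ and $\rho$ with weights $s$ and $1/2$.
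This gives $\CV$ a spin grading.
Linear functions on $Nt^j$ have spin $j+s$, vectors in $Nt^{-j}$ have spin $j-s$, and vectors in $\rho\,t^{-j}$ have spin $j-1/2$.
The components of $\Gr$ give a further grading by $\pi_1(G)$, the topological charge.
The group of automorphisms of $N$ commuting with $G$ acts on $\CV$.

\subsection{Example: the free chiral multiplet}

Let $G$ be trivial and $N=\C$.
Then $\mathbf 1_J$ is the Koszul complex on $\CO_J[f^{-1}]/\CO_J$.
So $\CV$ is freely generated, as a commutative algebra, by the derivatives of a boson $X$ and a fermion $\psi$.
The operator $X(z_1)$ is multiplication by the total residue of $X(t)/(t-z_1)$, and $\psi(z_2)$ is the wedge product with $1/(t-z_2)$.
These commute strictly.

Once $z_{12}$ is inverted, $X(z_1)$ differs from the corresponding operator on the first tensor factor by the residue at $z_2$.
Contraction with this linear form is a null-homotopy of the difference, and its commutator with $\psi(z_2)$ is $\pm1/z_{12}$.
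Another choice of homotopy gives the same class in \eqref{eq:comm}, because $\CV$ is commutative.
Thus $X(z)\psi(w)\sim\pm\Omega^0_{z-w}$.
The other brackets of generators vanish for reasons of degree and charge, and we recover the algebra $FC$ of \cite[Section 4.1]{GW}.

\section{Monopole sectors}
\label{sec:index}

We now compute the character of $\CV(G,N,\rho)$ using the $G_\CO$-orbits in the affine Grassmannian.

\subsection{The superconformal index}

Choose a maximal torus of $G$ and a torus of flavor symmetries of $N$.
We write $x$ for the variables of both tori, and $\oint$ for the constant term in the variables of the first.
Let $\alpha$, $\mu$, $\nu$ run over the roots and the weights of $N$ and $\rho$, with multiplicities.
For a coweight $m$, put
\[
\kappa(m)=\sum_\nu\nu(m)\nu+\sum_{\alpha>0}\alpha(m)\alpha,\qquad
\epsilon(m)=\sum_\nu\nu(m)+\sum_{\alpha>0}\alpha(m).
\]
Let $\mathfrak W_m$ be the stabilizer of $m$ in the Weyl group, and define
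\begin{multline*}
I_m=\frac{(-1)^{\epsilon(m)}}{|\mathfrak W_m|}\oint x^{\kappa(m)}
\prod_\alpha q^{-|\alpha(m)|/4}\big(1-q^{|\alpha(m)|/2}x^\alpha\big)\\
\times\prod_\mu\big(-q^{1/2-s}x^\mu\big)^{\mu(m)_-}
\frac{(q^{1-s+|\mu(m)|/2}x^\mu;q)_\infty}{(q^{s+|\mu(m)|/2}x^{-\mu};q)_\infty}.
\end{multline*}
This is the contribution of flux $m$ to the superconformal index \cite{IY}, for chiral multiplets of $R$-charge $2s$.
The effective Chern--Simons level is the bilinear form
\begin{equation}
\label{eq:level}
k=\kappa-\tfrac12\tr_N .
\end{equation}

\begin{theorem}
\label{thm:index}
The complex $A(\C,\{0\})$ has an exhaustive increasing filtration whose graded pieces $A_m$ are indexed by the dominant coweights.
The cohomology of $A_m$ is finite dimensional in each spin, and its character is $I_m$.

Suppose that each weight for spin, flavor and topological charge occurs in $H^\bullet A_m$ for only finitely many $m$.
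Then $\CV(G,N,\rho)$ has finite-dimensional weight spaces, and its character is the superconformal index $\sum_mw^{[m]}I_m$, where $[m]\in\pi_1(G)$ is the class of $m$.
\end{theorem}

\begin{proof}
Order the orbits $\Gr^m=G_\CO t^{-m}$ so that every initial segment has closed union, and filter \eqref{eq:A} by the support of $Z$.
For a fixed support the complexes in \eqref{eq:A} are uniformly bounded below.
Their colimit can therefore be computed among ordinary complexes of equivariant sheaves.
By excision, the $m$th graded piece is
\begin{equation}
\label{eq:Am}
\CA_m=\C[N_\CO]\otimes\RG\big(\Gr^m,\ \omega\otimes\det(E':E)\otimes\Lambda^\bullet(N_\CK/N_{E'})\big),
\end{equation}
where $\omega$ is the dualizing complex of the formal neighborhood of the orbit.
Since $\Gr$ is formally smooth, $\omega$ has an increasing filtration with associated graded $\Omega^{\mathrm{top}}_{\Gr^m}[\dim\Gr^m]\otimes\Sym(\text{normal bundle})$.

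Put $A_m=\RG(\CX,\CA_m)$.
This is the cohomology of the stabilizer of $t^{-m}$ with coefficients in the fiber at that point.
The stabilizer is the semidirect product of the centralizer of $m$ in $G$ with a pro-unipotent group.
So $A_m$ is computed by the invariants of the centralizer in a complex with the following generators.
Here $\alpha$ also runs over the zero weights of the adjoint representation.
\begin{itemize}
\item Functions on $N_\CO$ give bosons of weights $x^{-\mu}q^{j+s}$ for $j\geq0$.
\item $N_\CK/N_{E'}$ gives fermions of weights $x^\mu q^{j-s}$ for $j>\mu(m)$.
\item The normal space gives bosons of weights $x^\alpha q^j$ for $j>\alpha(m)_+$.
\item The pro-unipotent group gives fermions of weights $x^\alpha q^j$, where $j\geq\alpha(m)_+$ if $\alpha(m)\neq0$, and $j\geq1$ if $\alpha(m)=0$.
\end{itemize}
The free algebra on these generators is tensored with the line $\det\otimes\,\Omega^{\mathrm{top}}[\dim]$, whose character is
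\[
(-1)^{\epsilon(m)}\,x^{\kappa(m)}\,q^{\kappa(m,m)/2-\sum_{\alpha>0}\alpha(m)/2}.
\]
All bosons, and all but finitely many fermions, have positive spin.
This gives the finiteness statement.

The last two families of generators cancel except for a factor $1-q^{\alpha(m)_+}x^\alpha$ for each $\alpha$ with $\alpha(m)\neq0$.
The Weyl integration formula supplies $|\mathfrak W_m|^{-1}$ and the factors $1-x^\alpha$ for the roots with $\alpha(m)=0$.
If $\mu(m)<0$, the fermions of negative spin cancel against the lowest $\mu(m)_-$ bosons by $(1-u)/(1-u^{-1})=-u$.
The substitution $x\mapsto xq^{-m/2}$ does not change the constant term, and it turns the result into $I_m$.

The last assertion follows from the spectral sequence of the filtration.
\end{proof}

The sector $m=0$ has the generators of the perturbative BRST complex of \cite[Section 4.5.2]{GW}, with the constant ghost replaced by $G$-invariants.

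\subsection{A bound on spins}

Let $G_\CO^+$ be the kernel of $G_\CO\to G$, and put $\widetilde\CX=N_\CO/G_\CO^+$.
The algebra $C=\RG(\widetilde\CX,\CO)$ has non-negative spins, and its part of spin zero is $\C$.

\begin{lemma}
\label{lem:bound}
The spins in the cohomology of $\RG(\widetilde\CX,\CA_m)$ are at least
\[
\tfrac12\kappa(m,m)-\tfrac12\sum_\mu(\mu(m)_-)^2-O(|m|).
\]
\end{lemma}

\begin{proof}
The orbit $\Gr^m$ is an affine bundle over the flag variety $Gt^{-m}$.
Rescaling fixes this flag variety, and functions on the fibers have non-negative spin.
Along the flag variety, the sheaf in \eqref{eq:Am} has the stated bound: the only generators of negative spin are fermions of spins $-(j+s)$ with $0\leq j<\mu(m)_-$.
Functions on $N_\CO$ and cochains of $G_\CO^+$ have non-negative spin.
\end{proof}

\section{Duality}
\label{sec:duality}

Let $V,U,W$ be vector spaces of dimensions $r\geq1$, $r'\geq1$ and $N_f$.
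Put $e=r+r'$ and $s=1/4$.

\subsection{The two theories}

Consider the theories
\begin{align*}
G&=GL(V), & N&=V\otimes W^*, & \rho&=r'V+\det V,\\
G'&=GL(U), & N'&=U\otimes W, & \rho'&=rU+(\det U)^{-1}.
\end{align*}
In both cases $\kappa$ is $e$ times the trace form.
By \eqref{eq:level}, both theories have level $k=e-N_f/2$.
Passing to $\CV^{op}$ reverses orientation, which in physical terms replaces $k$ by $-k$.

\begin{theorem}
\label{thm:duality}
If $N_f<r+r'$, there is an isomorphism of raviolo vertex algebras
\[
\CV(G,N,\rho)\simeq\CV(G',N',\rho')^{op}.
\]
It preserves cohomological degree, spin and the action of $GL(W)$, and it changes the sign of the topological charge.
Both algebras are finite dimensional in each spin.
\end{theorem}

The finiteness follows from Theorem \ref{thm:index} and Lemma \ref{lem:bound}, because the bound in the lemma is at least $\frac12(e-N_f)|m|^2-O(|m|)$.
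To prove the isomorphism, we construct a bimodule which is free of rank one over each algebra.

\subsection{The interface}
\label{sec:interface}

Following \cite{DGP}, we use fermions valued in the representation
\[
H=(V\otimes U)\oplus(\det V\otimes(\det U)^{-1})
\]
of $G\times G'$.
Its restrictions to the two factors are $\rho$ and $\rho'$.

\begin{lemma}
The gerbe of $H$ is the product of the gerbes of $\rho$ and $\rho'$, compatibly with the structure maps of Lemma \ref{lem:loops}.
\end{lemma}

\begin{proof}
The gerbe of $H$ is defined by a graded central extension of the product of the two loop groups, split over arcs.
It suffices to show that the graded commutator of the two factors is trivial, for then multiplication gives a canonical isomorphism of extensions.

This commutator is bimultiplicative, and loop groups of special linear groups have no characters, even in families.
So we need only evaluate it on $\mathrm{diag}(a,1,\dots,1)$ and $\mathrm{diag}(b,1,\dots,1)$.
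Exactly two weight lines of $H$ are moved by both elements, through $ab$ and through $ab^{-1}$.
If $c$ denotes the graded commutator for a single line, the result is $c(a,b)c(a,b^{-1})=1$.
\end{proof}

Consider a classical point of $\CY_{J',J}\times_S\CY'_{J',J}$.
An extension of the two bundles gives a lattice $L$ of regular sections of $H$.
Contracting flavor indices gives a section $\langle X,X'\rangle\in L[g^{-1}]$ of the summand $V\otimes U$.
Define the Fock complex
\[
F=\colim_p\ \Lambda^\bullet(g^{-p}L/g^pL)\otimes\det(L/g^pL)^{-1},\qquad Q=\langle X,X'\rangle\wedge- .
\]
The transition maps are given by wedging with $\det(g^pL/g^{p+1}L)$.
Changing the extension multiplies $F$ by the relative determinant, so $F$ is a twisted sheaf.

These complexes are compatible with restriction to the disc around $J'$, and they are multiplicative for disjoint sets of points.
They also come with strictly compatible inclusions when $J'$ is enlarged.
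For $J'=\emptyset$ we have $F=\CO$, and the inclusion is the vacuum $\vac$.
These data lift our $\Pt$-algebra in spans to one in spans of pairs consisting of a presheaf and a twisted sheaf on it.
Consequently
\[
M(R,J)=\Hom(\mathbf 1_J\boxtimes\mathbf 1'_J,F)=\RG(\CX_J\times_S\CX'_J,F)
\]
is a $\Pt$-algebra in pointed right modules over $A\otimes A'$.
As in Theorem \ref{thm:main}, it satisfies base change and the K\"unneth formula.

For a single point, $F$ is the usual Fock space of $H(\!(t)\!)$ with differential $Q$.
It has non-negative spins, and $Q$ has spin zero because $2s=1/2$.
We write
\[
\gamma(h,z)=\sum_jz^j\,(ht^{-j-1})\wedge-\,,\qquad h\in V\otimes U,
\]
for the fermion field.
The Fock space is graded by the fermion numbers $d$ and $b$ of the two summands of $H$.

\subsection{Level-rank duality}

Let
\[
\Alc=\{\lambda\in\Z^r:\lambda_1\geq\dots\geq\lambda_r\geq\lambda_1-r'\}.
\]
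The affine algebra of $\mathfrak{gl}(V)$ acts on $F$ with level $r'\tr(xy)+\tr(x)\tr(y)$.
Its irreducible integrable modules $L(\lambda)$ are indexed by $\Alc$, and $L(\lambda)$ has top component $V_\lambda$.

The loop $\mathrm{diag}(t^{-1},1,\dots,1)$ acts on these labels by
\[
\sigma\lambda=(\lambda_r+r'+1,\ \lambda_1+1,\ \dots,\ \lambda_{r-1}+1).
\]
So the irreducible representations of the extended loop group are the sums $\bL(\lambda)=\bigoplus_{p\in\Z}L(\sigma^p\lambda)$.
The numbers $\ell_a=\lambda_a+r-a$ identify $\sigma$-orbits with $r$-element subsets of $\Z/e$.
Each orbit contains exactly one partition in the $r\times r'$ rectangle.

Primes denote the same objects for $U$.
We write $\lambda\nearrow\mu$ if $\mu$ is obtained from $\lambda$ by raising one entry by one.
We suppress the shifts of degree that come from determinant lines.

\begin{lemma}
\label{lem:levelrank}
\begin{enumerate}
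\item We have $F=\bigoplus\bL(\lambda)\otimes\bL'(\lambda^t)$, summed over the partitions in the rectangle.
The two Sugawara vectors add up to the conformal vector of $F$.
\item The part with $b=0$ is $\bigoplus_{\lambda\in\Alc}L(\lambda)\otimes L'(\lambda^\dagger)$, where $\dagger\colon\Alc\to\Alc'$ is a bijection.
The component of $\gamma$ from $\lambda$ to $\mu$ is nonzero if and only if $\lambda\nearrow\mu$, and also if and only if $\lambda^\dagger\nearrow\mu^\dagger$.
\end{enumerate}
\end{lemma}

\begin{proof}
The subspace $\Lambda^\bullet(V\otimes U\,t^{-1})\vac=\bigoplus V_\lambda\otimes U_{\lambda^t}$ has minimal spin for its charge.
It is therefore killed by the positive modes of both affine algebras, and $F$ contains the sum in (1).

To see that this sum is all of $F$, we count summands.
Frenkel's decomposition \cite{Frenkel,NT} says that the charge $d$ part of the Fock space of $V\otimes U$ has $\#\{\lambda\in\Alc:|\lambda|=d\}$ irreducible summands under $\widehat{\mathfrak{sl}}(V)\oplus\widehat{\mathfrak{sl}}(U)$ and the fermion number current.
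The centers of $\mathfrak{gl}(V)$ and $\mathfrak{gl}(U)$ span both fermion number currents of $F$.
So this is also the number of irreducible summands of $F$ with charges $(d,b)$.

The loops $\sigma$ and $\sigma'$ change $(d,b)$ by $(r',1)$ and $(r,-1)$.
Thus $L(\sigma^p\lambda)\otimes L'(\sigma'^{p'}\lambda^t)$ has $b=p-p'$ and $d=|\sigma^p\lambda|-br$.
Since adding $(1,\dots,1)$ preserves $\Alc$, the two counts agree.
The two central charges add up to $rr'+1$, so the statement about conformal vectors follows from unitarity.
Taking $p=p'$ gives the decomposition in (2).

An intertwining operator of type $V$ is determined by its top component.
So a nonzero component of $\gamma$ forces $\lambda\nearrow\mu$ and $\lambda^\dagger\nearrow\mu^\dagger$.

For the converse, consider $\sigma$, $\sigma'$ and the operator which shifts $b$ by one.
They conjugate $\gamma$ to itself, up to signs, powers of $z$ and permutations of components.
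They act on the label $\lambda$ by $\sigma$, by the identity, and by adding $(1,\dots,1)$.
A step $\lambda\nearrow\mu$ moves one element of $\{\ell_a\}\subset\Z/e$ to a vacant neighbor.
Using the three operators, we may assume that it moves $0$ to $1$ and that $\lambda,\mu$ both lie in the rectangle.
Then one mode of $\gamma$ sends the highest weight vector for $\lambda$ to the one for $\mu$.
The same argument applies to $U$.
\end{proof}

For a $G_\CO$-module $B$, let $\Ind(B)$ denote $i_!B$ in the theory with $N=0$.
Its underlying complex is
\[
\colim_Z\RG\big(Z,\omega_Z\otimes\det(E':E)\otimes B_{E'}\big).
\]
We need two classical results \cite[Sections 8.3 and 9.1]{Kumar}.
\begin{itemize}
\item $L(\lambda)$ has a Bernstein--Gelfand--Gelfand resolution $I^0\to I^1\to\cdots$.
Here $I^i$ is the sum of the contragredient parabolic Verma modules with top components $V_{w\cdot\lambda}$, for the minimal coset representatives $w$ of length $i$ in the affine Weyl group.
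These modules are coinduced from $G$ to $G_\CO$, and hence injective.
\item By the Borel--Weil--Bott theorem, $\Ind(V_\nu)=\bL(\lambda)[i]$ if $\nu=w\cdot\lambda$ with $w$ of length $i$.
If $\nu$ is not of this form, then $\Ind(V_\nu)=0$.
\end{itemize}
Both are usually stated for $SL(V)$.
They pass to $GL(V)$ because each component of $\Gr$ is a translate of the product of $\Gr_{SL(V)}$ with a formal group, whose distributions form the Heisenberg Fock module.

\begin{lemma}
\label{lem:ind}
For a finite-dimensional graded $G_\CO$-module $B$, the map
\[
\Ind(B)\to\bigoplus_{\lambda\in\Alc}\bL(\lambda)\otimes\RHom_{G_\CO}(B,L(\lambda))^*
\]
adjoint to coevaluation is a quasi-isomorphism.
\end{lemma}

\begin{proof}
We may assume $B=V_\nu$.
By the two results above, either both sides vanish or both are the same irreducible representation in the same degree.
In the second case the map is nonzero, because its composite with $B\to\Ind(B)$ is the coevaluation.
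\end{proof}

\subsection{Conformal blocks and the Cherednik algebra}

Let $\mathsf H$ be the rational Cherednik algebra of $S_n$ at parameter $1/e$.
It is generated by $S_n$, commuting elements $z_1,\dots,z_n$ and commuting elements $y_1,\dots,y_n$.
The $z_i$ and $y_i$ are permuted by $S_n$, and
\[
[y_i,z_j]=\tfrac1e s_{ij}\quad(i\neq j),\qquad [y_i,z_i]=1-\tfrac1e\sum_{j\neq i}s_{ij}.
\]
The next lemma is where the number of flavors meets the level.

\begin{lemma}
\label{lem:torsion}
Let $T$ be a graded $\mathsf H$-module which is finitely generated and torsion over $\C[z]=\C[z_1,\dots,z_n]$.
If $\dim W<e$, then
\[
\big((W^*)^{\otimes n}\otimes\sgn\otimes T\big)^{S_n}=0 .
\]
\end{lemma}

\begin{proof}
The module $T$ lies in category $\CO$, so it has finite length and we may assume that it is simple.
By \cite[Section 3]{BE}, its support is the $S_n$-orbit of the fixed space of a parabolic subgroup $S'$.
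Moreover, its completion at a generic point of that space is, $S'$-equivariantly, the tensor product of formal functions on the fixed space with a nonzero finite-dimensional module for the Cherednik algebra of $S'$.
Since $T$ is torsion, $S'\neq1$.

By \cite[Theorem 1.2]{BEG}, the Cherednik algebra of $S_m$ on its reflection representation, at parameter $1/e$ and with $m>1$, has nonzero finite-dimensional modules only when $m=e$.
In that case the only simple one is one dimensional, with trivial action of $S_e$.
So $S'$ contains a factor $S_e$ which acts trivially on the completion.
As $\Lambda^eW^*=0$, the invariants in the statement vanish at a generic point of the support.

Finally, the elements of $T$ supported on a smaller $S_n$-stable closed set form a submodule, which must be zero.
So the invariants vanish altogether.
\end{proof}

Fix $\lambda\in\Alc$ with $|\lambda|=n$.
Using graded homomorphisms, define
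\[
P=\Hom_{G_\CO}\big((V\otimes\CK/\CO)^{\otimes n},I^\bullet\big),
\]
which computes $\RHom$ into $L(\lambda)$.
Let $z_i$ act as multiplication by $t$ on the $i$th factor.
Projection to top components identifies $P^i$ with the sum of the spaces $\Hom_G(V^{\otimes n},V_{w\cdot\lambda})\otimes\C[z]$.
So $P$ is a finite complex of finite free $\C[z]$-modules in degrees $\geq0$.
Define $P'$ in the same way from $U$ and $\lambda^\dagger$.

An element of $P^i$ can be written as a series $\varphi(z)\colon V^{\otimes n}\to I^i$ intertwining $xt^k$ with $\sum_jz_j^kx^{(j)}$.
Away from the diagonals, such series carry the flat Knizhnik--Zamolodchikov connection
\[
\nabla_j\varphi=\partial_j\varphi-\frac1e\sum_{l\neq j}\frac{\varphi\circ\pi_{jl}}{z_{jl}}
-\frac1e\sum_{k\geq0}\sum_{a,b}z_j^k\,(E_{ab}t^{-k-1})\,\varphi\circ E_{ba}^{(j)} .
\]
Here $\pi_{jl}$ exchanges two tensor factors.
The denominator is $e$ because the level plus half the Killing form is $e\tr(xy)$.

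Let $s_{jl}$ exchange both the tensor factors and the variables, and put
\begin{equation}
\label{eq:dunkl}
y_j=\nabla_j+\frac1e\sum_{l\neq j}\frac{s_{jl}}{z_{jl}} .
\end{equation}
On top components the last term of $\nabla_j$ disappears, and \eqref{eq:dunkl} is the usual Dunkl operator on a standard module.
The connection is natural in the affine module, so $P$ and $P'$ are complexes of $\mathsf H$-modules.
This is Suzuki's construction \cite{Suzuki}.

Let $P^\vee=\Hom_{\C[z]}(P,\C[z])\otimes\sgn$, and define $y_j$ on it by \eqref{eq:dunkl} using the dual connection.
Then
\[
\langle y_j\xi,\varphi\rangle=\partial_j\langle\xi,\varphi\rangle-\langle\xi,y_j\varphi\rangle
+\frac1e\sum_{l\neq j}\frac{(1-s_{jl})\langle\xi,s_{jl}\varphi\rangle}{z_{jl}}
\]
is a polynomial.
So $P^\vee$ is also a complex of $\mathsf H$-modules, in degrees $\leq0$.

The series $\gamma(z_1)\cdots\gamma(z_n)\vac$ is regular and antisymmetric, and it intertwines both current algebras.
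Its component in $L(\lambda)\otimes L'(\lambda^\dagger)$ is therefore an element $\varpi\in P^0\otimes_{\C[z]}P'^0$ killed by both differentials.
Contraction with $\varpi$ is an $S_n$-equivariant chain map
\[
u\colon P^\vee\to P' .
\]

\begin{prop}
\label{prop:blocks}
The map $u$ is $\mathsf H$-linear, and it is a quasi-isomorphism away from the diagonals.
\end{prop}

\begin{proof}
The field $\gamma$ is primary for both affine algebras.
By Lemma \ref{lem:levelrank}(1), its derivative is given by the sum of the two Sugawara operators.
So $\varpi$ is flat for the tensor product of the two connections, and $u$ commutes with the operators \eqref{eq:dunkl}.

At distinct points $z_j$, the fiber of $P$ is dual to the relative homology of $(\mathfrak g[t],\mathfrak g)$ with coefficients in the restricted dual of $L(\lambda)$ tensored with the evaluation modules $V(z_j)$.
Teleman's theorem \cite{Teleman} states that this homology is concentrated in degree zero, with dimension given by the fusion rules.
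(The Heisenberg factor of $L(\lambda)$ is coinduced and does not contribute.)
By the Pieri rule, this dimension is the number of paths $0\nearrow\cdots\nearrow\lambda$ in $\Alc$.
The same holds for $P'$, and by Lemma \ref{lem:levelrank}(2) the two sets of paths correspond under $\dagger$.

It remains to show that the rank of $\varpi$ is the number of paths.
This is a form of the level-rank duality of Nakanishi and Tsuchiya \cite{NT}, and we recall the argument.
Intertwining operators for a tensor product are tensor products of intertwining operators \cite[Theorem 2.10]{ADL}, and those of type $V$ or $U$ are unique up to scale.
Hence
\[
\varpi=\sum_{\text{paths }p}\beta_p\otimes\beta'_p\qquad\text{for }|z_1|>\dots>|z_n|,
\]
where $\beta_p$ and $\beta'_p$ are compositions of intertwining operators along $p$.
These operators are nonzero by Lemma \ref{lem:levelrank}(2).
The kernel of an intertwining operator is a submodule, so the compositions are nonzero as well.

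The top components of the $\beta_p$ are thus nonzero solutions of the Knizhnik--Zamolodchikov equations \cite[Lecture 3]{EFK}.
A step which raises the entry $\mu_a$ of $\mu$ contributes the exponent $(\mu_a-a+1)/e$, modulo $\Z$, to the corresponding variable.
For fixed $\mu\in\Alc$ these exponents are distinct.
So different paths give solutions with different monodromy, and these solutions are linearly independent at every point.
The same applies to the $\beta'_p$, which proves the claim.
\end{proof}

\subsection{Boundary operators}

Now set $X=0$, so that $Q=0$.
For $v\in N_\CK$, wedging with $\langle v,X'\rangle$ is an odd operator on $\C[N'_\CO]\otimes F$.
These operators anticommute, they commute with $G'_\CO$, and they kill the vacuum when $v\in N_\CO$.
They therefore give a $G_\CO$-equivariant map
\begin{equation}
\label{eq:psi}
v_1\wedge\dots\wedge v_n\mapsto\langle v_1,X'\rangle\wedge\dots\wedge\langle v_n,X'\rangle\wedge\vac
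\end{equation}
from $\Lambda^\bullet(N_\CK/N_\CO)$ to the $G'_\CO$-invariants.
Its adjoint is a map
\[
\beta\colon\Ind\big(\Lambda^\bullet(N_\CK/N_\CO)\big)\longrightarrow\RG\big(G'_\CO,\ \C[N'_\CO]\otimes F\big).
\]
The source is the space of operators on the Dirichlet boundary of the first theory.
The target is the space of operators on the Neumann boundary of the second, with boundary fermions \cite{DGP,CDG}.

\begin{prop}
\label{prop:boundary}
If $N_f<e$, then $\beta$ is a quasi-isomorphism.
\end{prop}

\begin{proof}
The map $\beta$ sends the part induced from $\Lambda^n$ to the part of degree $n$ in $X'$.
Fix $n$, and identify $(\CK/\CO)^{\otimes n}$ with the graded dual $\C[z]^*$.
By Lemmas \ref{lem:ind} and \ref{lem:levelrank}, both sides are sums, over $\lambda\in\Alc$ with $|\lambda|=n$, of $\bL(\lambda)$ tensored with a multiplicity complex.

The graded dual of $P$ is $\Hom_{\C[z]}(P,\C[z])\otimes_{\C[z]}\C[z]^*$.
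Since we take an exterior power, the multiplicity complex of the source is
\[
\big((W^*)^{\otimes n}\otimes P^\vee\otimes_{\C[z]}\C[z]^*\big)^{S_n}.
\]

For the target, the polynomials of degree $n$ on $N'_\CO$ form $\Sym^n(U^*\otimes W^*\otimes\CK/\CO)$.
Multiplying series and discarding regular terms gives a map
\[
P'\otimes_{\C[z]}\C[z]^*\to\big((U^*\otimes\CK/\CO)^{\otimes n}\otimes I'^\bullet\big)^{G'_\CO}.
\]
It is an isomorphism, as one sees on top components, because the terms of $I'^\bullet$ are coinduced.
So the multiplicity complex of the target is
\[
\big((W^*)^{\otimes n}\otimes P'\otimes_{\C[z]}\C[z]^*\big)^{S_n}.
\]

The generating series of \eqref{eq:psi} is $\gamma(z_1)\cdots\gamma(z_n)\vac$ contracted with $X'(z_1),\dots,X'(z_n)$.
By Lemma \ref{lem:ind}, $\beta$ is therefore induced by $u$ on multiplicity complexes.

Let $\Sigma=\C[z]^{S_n}$.
Antisymmetrizing and dividing by the Vandermonde determinant gives $\Hom_\Sigma(\C[z],\Sigma)\simeq\C[z]\otimes\sgn$.
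Hence $\C[z]^*\simeq(\C[z]\otimes\sgn)\otimes_\Sigma\Sigma^*$.
The multiplicity of $\bL(\lambda)$ in the cone of $\beta$ is thus
\[
\big((W^*)^{\otimes n}\otimes\sgn\otimes\mathrm{Cone}(u)\big)^{S_n}\otimes_\Sigma\Sigma^* .
\]
By Proposition \ref{prop:blocks}, the cohomology groups of $\mathrm{Cone}(u)$ are finitely generated torsion $\mathsf H$-modules.
So the first tensor factor is acyclic by Lemma \ref{lem:torsion}.
\end{proof}

\subsection{Bulk operators}

\begin{proof}[Proof of Theorem \ref{thm:duality}]
We first show that acting on the vacuum is an equivalence $A\to M$ for a single point.
This map is obtained by taking $G$-invariants in a map of graded $C$-modules
\begin{equation}
\label{eq:Cmod}
\RG(\widetilde\CX,\CA)\to\RG(\widetilde\CX\times\CX',F).
\end{equation}
Both sides are bounded below in spin.
For the source this follows from Lemma \ref{lem:bound} and $N_f<e$; for the target it holds because $F$ has non-negative spins.
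The algebra $C$ is non-negatively graded with $\C$ in spin zero.
By the graded Nakayama lemma, it suffices to check \eqref{eq:Cmod} after applying $-\otimes_C\C$.

The sheaves $\CA$ and $F$ are built by extensions and colimits from sheaves which are trivial along $\widetilde\CX$.
On such sheaves, $-\otimes_C\C$ is restriction to the origin of $\widetilde\CX$.
So we must identify the map $\mathbf 1\boxtimes\CO_{\CX'}\to F$ defined by the vacuum, at $X=0$.

Factor $i$ through $j\colon N_\CO/G_\CO\to N_\CK/G_\CO$.
The object $j_!\CO$ is the Koszul complex $\Lambda^\bullet(N_\CK/N_\CO)$, with differential $X\wedge-$.
Formula \eqref{eq:psi} defines a chain map from this complex to $(F,Q)$.
It sends $1$ to $\vac$, so it is the map adjoint to the vacuum.
By base change to $X=0$, the reduction of \eqref{eq:Cmod} is $\beta$.
It is an equivalence by Proposition \ref{prop:boundary}.

Now exchange $(V,W^*)$ with $(U,W)$.
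This replaces the second summand of $H$ by its dual, which changes the Fock space only by the sign of $b$.
So the same argument shows that $A'\to M$ is an equivalence for a single point.

For a general color $(R,J)$, stratify $\Spec R$ by smooth affine locally closed subschemes on which any two points of $J$ either coincide or have invertible difference.
By base change and the K\"unneth formula, the cones of $A(R,J)\to M(R,J)$ and $A'(R,J)\to M(R,J)$ vanish on every stratum.
Hence they vanish.

Thus $M$ is a $\Pt$-algebra in pointed bimodules which are free of rank one on each side, on the marked vector.
Such a bimodule is the same thing as an equivalence of algebras, compatibly with tensor products \cite[Section 4.8.5]{HA}.
We obtain an equivalence of factorization families $A\simeq(A')^{op}$, and Theorem \ref{thm:family} gives the isomorphism of raviolo vertex algebras.

The isomorphism matches two operators when they create the same state in $H^\bullet M$ from the vacuum.
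So it preserves degree, spin and the action of $GL(W)$.
The topological charges of the two theories become $b$ and $-b$, respectively.
\end{proof}

The proof also gives a description of the non-perturbative operators in which no monopoles appear.
As graded vector spaces, both algebras in Theorem \ref{thm:duality} are the cohomology of the relative Lie algebra complex
\[
C^\bullet\big(\mathfrak g[\![t]\!]\oplus\mathfrak g'[\![t]\!],\ \mathfrak g\oplus\mathfrak g';\ \C[N_\CO\times N'_\CO]\otimes F\big),
\]
with $Q$ added to the differential.

\end{document}
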